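\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Free probability bounds random matrices in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
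We prove that the expected largest eigenvalue of a sum of independently rotated real symmetric or Hermitian matrices is at most the right edge of the free convolution of their spectral distributions.
There is no error term, and no assumption on the dimension, the spectra, or the number of summands.
For unitary rotations we show further that the R-transform of the sum is subadditive in expectation, and that the large deviation upper bound for the largest eigenvalue holds in each dimension with no prefactor.
For orthogonal rotations the tail bound has a small explicit prefactor.
Thus the basic inequality of finite free probability, which concerns expected characteristic polynomials, also holds for the random matrices themselves.
As an application we obtain a dimension-free Bernstein inequality whose constants are those of the Tracy--Widom law.
\end{abstract}

\section{Introduction}\label{sec:intro}

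Free probability describes sums of randomly rotated matrices as the dimension tends to infinity.
Finite free probability \cite{Marcus} works in a fixed dimension, and does so by passing from the random matrix to its expected characteristic polynomial.
The inequality that drives its applications, due to Marcus, Spielman and Srivastava \cite{MSS}, says that the roots of this polynomial never exceed the edge predicted by free probability.

That inequality leads to the existence of one good matrix, but it does not describe a typical one.
In the closing section of \cite{Marcus}, Marcus singles out concentration of measure as something the theory needs in order to be widely applicable.
The goal of this paper is to supply it for the additive convolution, without giving up either the fixed dimension or the exact free constant.

\subsection{Convolutions and the free edge}\label{sec:setup}

Fix $d\ge2$.
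We treat two cases together.
When $\beta=1$, $\cH$ denotes the real symmetric $d\times d$ matrices and rotations are orthogonal.
When $\beta=2$, $\cH$ denotes the Hermitian matrices and rotations are unitary.
We write $\lambda_1(A)\ge\dots\ge\lambda_d(A)$ for the eigenvalues of $A\in\cH$, $\Tr$ for the trace, and $\tr=\frac1d\Tr$.

The Cauchy transform $G_A(x)=\tr(xI-A)^{-1}$ is a decreasing bijection from $(\lambda_1(A),\infty)$ to $(0,\infty)$.
Let $K_A$ be its inverse and let
\[
R_A(u)=K_A(u)-\frac1u\qquad(u>0)
\]
be the R-transform of the spectral distribution $\mu_A$.

Throughout, $A_1,\dots,A_m\in\cH$ are fixed, $U_1,\dots,U_m$ are independent Haar rotations, and
\[
M=\sum_{i=1}^m U_iA_iU_i^*.
\]
The free prediction for $M$ is encoded in
\begin{equation}\label{eq:K}
K(u)=\frac1u+\sum_{i=1}^mR_{A_i}(u),\qquad
\rho=\inf_{u>0}K(u),\qquad
\cI(x)=\int_0^\infty\bigl(x-K(u)\bigr)_+\dd u .
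\end{equation}
The number $\rho$ is the right endpoint of the support of $\mu_{A_1}\boxplus\dots\boxplus\mu_{A_m}$ (see Corollary~\ref{cor:edge}), and $\cI(x)>0$ exactly when $x>\rho$.

The polynomial $\E\det(xI-M)$ is the finite free convolution of the characteristic polynomials of the $A_i$.
The inequality of \cite{MSS} states that the R-transform of its root distribution is at most $\sum_iR_{A_i}(u)$ for all $u>0$.
In particular, its largest root is at most $\rho$.

\subsection{Previous Work}

On the side of polynomials, the inequality of \cite{MSS} has been refined by Leake and Ryder \cite{LR}, by Kunisky, Spielman and Yu \cite{KSY}, and by Yu \cite{Yu}.
These results concern expected characteristic polynomials only.

For the random matrix $M$, the sharp results are asymptotic.
Collins and Male \cite{CM} proved that $\lambda_1(M)$ converges to the free edge when there are no outliers.
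Ji and Park \cite{JP} proved a Tracy--Widom limit under regularity assumptions.
Guionnet and Ma\"ida \cite{GM} proved a large deviation principle for two summands; see also \cite{MP}.

In a fixed dimension, the matrix Bernstein inequality \cite{Tropp} loses a factor depending on $d$.
The inequalities of Bandeira, Boedihardjo and van Handel \cite{BBvH} and of Brailovskaya and van Handel \cite{BvH} apply to far more general models and have a free leading term, but carry additive errors that involve $\log d$.
Bounds with no error at all are classical for Gaussian and Wishart matrices, where they follow from the comparison theorems of Slepian and Gordon \cite{DS}.
Collins and Yamagishi \cite{CY} recently applied Gaussian comparison to sums with matrix coefficients.
We know of no earlier error-free bound of this kind for rotated matrices with general spectra.

We borrow several ideas.
Integration by parts on the group was used for this model by Pastur and Vasilchuk \cite{PV}.
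Tilting by a spherical integral is the method of \cite{GM}.
Discarding a squared Gibbs average because of its sign is familiar from Guerra's bound for spin glasses \cite{Guerra}.
Our use of two temperatures at once was suggested by the moment generating function identities of stationary last passage percolation \cite{EJS}.
The main new ingredient is the identity in Lemma~\ref{lem:weights}.

\subsection{New Results}

Our first theorem says that the free edge bounds the mean.

\begin{theorem}\label{thm:mean}
For $\beta=1$ and for $\beta=2$, we have $\E\,\lambda_1(M)\le\rho$.
\end{theorem}

The second bounds the entire upper tail.

\begin{theorem}\label{thm:tail}
Let $x\in\R$.
If $\beta=2$, then for every $1\le k\le d$,
\[
\Prob\{\lambda_k(M)\ge x\}\le e^{-kd\,\cI(x)} .
\]
If $\beta=1$, then
\[
\Prob\{\lambda_1(M)\ge x\}\le 5\sqrt{1+d\,\cI(x)}\;e^{-d\,\cI(x)/2}.
\]
When $\cI(x)=\infty$, both bounds are read as $0$.
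\end{theorem}

For $m=2$ and $x\ge\rho$, the function $\frac\beta2\cI$ is the rate function of \cite{GM}.
So for $\beta=2$ the large deviation upper bound is already true before any limit is taken, as it is in Cram\'er's theorem for scalar sums.

The third theorem is the direct counterpart of the inequality of \cite{MSS}, with the expectation moved outside the transform.

\begin{theorem}\label{thm:R}
If $\beta=2$, then $\E\,R_M(u)\le\sum_{i=1}^mR_{A_i}(u)$ for all $u>0$.
\end{theorem}

Theorem~\ref{thm:R} is false for $\beta=1$ (Remark~\ref{rem:real}), so the real case of Theorem~\ref{thm:mean} needs a further idea.
Replacing each $A_i$ by $-A_i$ gives the corresponding statements at the lower edge.

\subsection{Organization}

Section~\ref{sec:prelims} collects the tools we need.
Section~\ref{sec:admissible} proves a general inequality from which all three theorems follow.
Section~\ref{sec:unitary} treats unitary rotations and Section~\ref{sec:orthogonal} treats orthogonal ones.
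Section~\ref{sec:applications} gives applications, and Section~\ref{sec:conclusions} lists some open questions.

\section{Preliminaries}\label{sec:prelims}

Since $U_i$ is Haar distributed, we may assume that each $A_i$ is diagonal.
A function on $\cH$ is \emph{invariant} if it is unchanged by rotations.
Gradients are taken with respect to the inner product $\Tr(XY)$, and $\partial_X$ is the derivative in the direction $X$.

\subsection{Convexity of the free transform}

\begin{lemma}\label{lem:convex}
The function $\sigma\mapsto K(1/\sigma)$ is convex on $(0,\infty)$.
In particular, $\{u:K(u)\le x\}$ is an interval for each $x$.
\end{lemma}
\begin{proof}
Let $A$ be diagonal and let $\mathbf 1$ be the all-ones vector.
The largest eigenvalue of $A+\frac\sigma d\mathbf 1\mathbf 1^T$ is the solution $x>\lambda_1(A)$ of $\sigma G_A(x)=1$, which is $K_A(1/\sigma)$.
This is convex in $\sigma$, and $K(1/\sigma)=\sum_iK_{A_i}(1/\sigma)-(m-1)\sigma$.
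\end{proof}

\subsection{A commutator form}

Let $e_1,\dots,e_d$ be an orthonormal basis (real if $\beta=1$), let $z\in\R^d$, and put $Z=\sum_jz_je_je_j^*$.
Indices $j,l$ will always refer to this basis, and indices $r,s$ to an eigenbasis of the matrix at which a function is evaluated.
For $P,Q\in\cH$ define
\[
\cE(P,Q)=\sum_{j<l}(z_j-z_l)^2\re\bigl(P_{jl}\overline{Q_{jl}}\bigr)=\tfrac12\Tr\bigl([Z,P][Q,Z]\bigr).
\]
If $P$ and $Q$ have a common eigenbasis, with eigenvalues $p_r$ and $q_r$, then computing the trace in that basis gives
\begin{equation}\label{eq:Eform}
\cE(P,Q)=\sum_{r<s}|Z_{rs}|^2(p_r-p_s)(q_r-q_s).
\end{equation}
We will also use the elementary identity, valid for $p\in\C^d$,
\begin{equation}\label{eq:lagrange}
\sum_{j<l}(z_j-z_l)^2\re(p_j\overline{p_l})
=\re\Bigl[\Bigl(\sum_jz_j^2p_j\Bigr)\overline{\sum_jp_j}\,\Bigr]-\Bigl|\sum_jz_jp_j\Bigr|^2 .
\end{equation}

\begin{lemma}\label{lem:monotone}
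If $f$ and $g$ are smooth, convex and invariant, then $\cE(\nabla f(Y),\nabla g(Y))\ge0$ for all $Y\in\cH$.
\end{lemma}
\begin{proof}
Work in an eigenbasis of $Y$, with eigenvalues $\lambda_r$.
Conjugation by a diagonal sign matrix fixes $Y$, so it fixes $\nabla f(Y)$.
Hence $\nabla f(Y)$ is diagonal, with entries $p_r$ say.
Let $Y'$ be obtained by exchanging $\lambda_r$ and $\lambda_s$.
Then $\nabla f(Y')$ is obtained by exchanging $p_r$ and $p_s$.
If $\lambda_r=\lambda_s$ this gives $p_r=p_s$, and in general convexity gives
\[
0\le\Tr\bigl[(\nabla f(Y)-\nabla f(Y'))(Y-Y')\bigr]=2(p_r-p_s)(\lambda_r-\lambda_s).
\]
The same holds for $g$, so every term in Equation~(\ref{eq:Eform}) is nonnegative.
\end{proof}

\subsection{Spherical integrals}

Let $\Pi$ be a uniformly random orthogonal projection of rank $k$, on $\R^d$ if $\beta=1$ and on $\C^d$ if $\beta=2$.
For $w>0$ define
\[
F_w(Y)=\int\exp\Bigl(\frac{\beta w}2\Tr(\Pi Y)\Bigr)\dd\Pi .
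\]
This is a smooth, convex, invariant function of $Y$.
We write $\langle\cdot\rangle$ for the average under the probability measure proportional to the integrand.
Let $S_k(Y)=\lambda_1(Y)+\dots+\lambda_k(Y)$.

\begin{lemma}\label{lem:scaling}
For $\beta=2$, the function $w\mapsto w^{k(d-k)}e^{-wS_k(Y)}F_w(Y)$ is nondecreasing.
\end{lemma}
\begin{proof}
We may take $Y$ diagonal.
The eigenvalues of the leading principal submatrices of $\Pi$ form a uniformly random point of the Gelfand--Tsetlin polytope $\mathcal P$ with top row $(1^k,0^{d-k})$, which has dimension $k(d-k)$ \cite{GS,Bary}.
The diagonal entries of $\Pi$ are affine functions of this point.
(For $k=1$ this is the familiar fact that the diagonal of $\Pi$ is uniform on the simplex.)

Thus $S_k(Y)-\Tr(\Pi Y)$ is an affine function $\ell$ on $\mathcal P$.
It vanishes at the point given by a suitable coordinate projection, which we take as the origin.
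Up to a constant, the function in the lemma is
\[
w^{k(d-k)}\int_{\mathcal P}e^{-w\ell}=\int_{w\mathcal P}e^{-\ell}.
\]
The sets $w\mathcal P$ increase with $w$, because $\mathcal P$ is convex and contains the origin.
\end{proof}

\subsection{Integration by parts}

Given an orthonormal basis and $j\ne l$, consider the directions
\[
X_\epsilon=\epsilon\,e_je_l^*+\bar\epsilon\,e_le_j^*,
\]
where $\epsilon=1$ if $\beta=1$, and $\epsilon\in\{1,\sqrt{-1}\}$ if $\beta=2$.
For a smooth map $\Phi:\cH\to\cH$ put
\[
\cD_{jl}\Phi=\frac1{2\beta}\sum_\epsilon\Tr\bigl(X_\epsilon\,\partial_{X_\epsilon}\Phi\bigr).
\]
If $W$ is a smooth positive function on $\cH$, the product rule reads
\begin{equation}\label{eq:product}
\frac{\cD_{jl}(W\Phi)}W=\cD_{jl}\Phi+\frac2\beta\re\Bigl(\Phi_{jl}\,\overline{(\nabla\log W)_{jl}}\Bigr).
\end{equation}

\begin{lemma}\label{lem:parts}
Fix $i$, let $A_i=\mathrm{diag}(a_1,\dots,a_d)$, and let $e_1,\dots,e_d$ be the columns of $U_i$.
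Then, for every smooth $\Phi:\cH\to\cH$,
\[
\E\bigl[\Phi(M)_{jj}-\Phi(M)_{ll}\bigr]=(a_j-a_l)\,\E\,\cD_{jl}\Phi(M).
\]
\end{lemma}
\begin{proof}
Let $T=\bar\epsilon\,e_le_j^*-\epsilon\,e_je_l^*$.
The matrix $U_i^*TU_i$ is deterministic and skew, so replacing $U_i$ by $e^{tT}U_i=U_ie^{tU_i^*TU_i}$ preserves Haar measure.
At $t=0$, the derivatives of $M$ and of $X_\epsilon$ are
\[
[T,U_iA_iU_i^*]=(a_j-a_l)X_\epsilon
\qquad\text{and}\qquad
[T,X_\epsilon]=-2(e_je_j^*-e_le_l^*).
\]
Differentiating $\E\Tr(X_\epsilon\Phi(M))$, which does not depend on $t$, gives
\[
2\,\E[\Phi_{jj}-\Phi_{ll}]=(a_j-a_l)\,\E\Tr(X_\epsilon\,\partial_{X_\epsilon}\Phi).
\]
Now average over $\epsilon$.
\end{proof}

\section{Admissible pairs}\label{sec:admissible}

The diagonal entries $y_j=(\omega-a_j)^{-1}$ of a resolvent satisfy $y_j-y_l=(a_j-a_l)y_jy_l$.
The usual route to free convolution shows that the relations of Lemma~\ref{lem:parts} are close to these and then estimates the error.
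We will instead add the relations together with weights chosen so that every error has the same sign.

\begin{lemma}\label{lem:weights}
Let $A=\mathrm{diag}(a_1,\dots,a_d)$, let $w>0$, and let $\omega=K_A(w/d)$.
For $\zeta\ge\omega$ put
\[
z_j(\zeta)=\frac1{\zeta-a_j},\qquad y_j=z_j(\omega),\qquad H(\zeta)=\sum_jy_jz_j(\zeta),
\]
and define
\[
c_{jl}=w\int_\omega^\infty\frac{z_jz_l(z_j-z_l)}{H^2}\dd\zeta,
\qquad
\gamma_{jl}=w\int_\omega^\infty\frac{(z_j-z_l)^2}{H^2}\dd\zeta .
\]
Then $\gamma_{jl}=(a_j-a_l)c_{jl}$, and every $g\in\R^d$ with $\sum_jg_j=w$ satisfies
\begin{equation}\label{eq:identity}
\sum_{j<l}\bigl[c_{jl}(g_j-g_l)-\gamma_{jl}g_jg_l\bigr]
=\sum_ja_jg_j-wR_A(w/d)+w\int_\omega^\infty\frac{\bigl(\sum_jz_j(g_j-y_j)\bigr)^2}{H^2}\dd\zeta .
\end{equation}
\end{lemma}
\begin{proof}
We have $\sum_jy_j=w$, so $H(\zeta)\sim w/\zeta$ as $\zeta\to\infty$.
We also have $z_j-z_l=(a_j-a_l)z_jz_l$.
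This shows that the integrals converge and that $\gamma_{jl}=(a_j-a_l)c_{jl}$.

Write $g=y+\delta$, so that $\sum_j\delta_j=0$, and expand the left side of Equation~(\ref{eq:identity}) in $\delta$.
The constant term vanishes, because $y_j-y_l=(a_j-a_l)y_jy_l$.
By Equation~(\ref{eq:lagrange}),
\[
-\sum_{j<l}(z_j-z_l)^2\delta_j\delta_l=\Bigl(\sum_jz_j\delta_j\Bigr)^2,
\]
so the quadratic term is the integral on the right side.

Since $c_{lj}=-c_{jl}$, the coefficient of $\delta_j$ in the linear term is
\[
\sum_lc_{jl}\bigl(1-(a_j-a_l)y_l\bigr)=\frac1{y_j}\sum_lc_{jl}\,y_l .
\]
The integrand in the last sum is an exact derivative:
\[
\frac1{H^2}\sum_ly_lz_jz_l(z_j-z_l)=\frac{z_j^2H+z_jH'}{H^2}=-\Bigl(\frac{z_j}H\Bigr)' .
\]
As $z_j/H\to1/w$ at infinity, we get $\sum_lc_{jl}y_l=wy_j/H(\omega)-1$.
The coefficient of $\delta_j$ is therefore $w/H(\omega)-\omega+a_j$, and the linear term is $\sum_ja_j\delta_j$.
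Finally, $\sum_ja_jy_j=\omega w-d=wR_A(w/d)$.
\end{proof}

It will matter that $\gamma_{jl}$ is a positive mixture of squared differences $(z_j-z_l)^2$.
This is what allows the following definition to be so weak.

\begin{definition}
Let $w>0$.
A pair of smooth maps $W:\cH\to(0,\infty)$ and $\Phi:\cH\to\cH$ is \emph{$w$-admissible} if $\Tr\Phi=w$ identically and
\begin{equation}\label{eq:admissible}
\sum_{j<l}(z_j-z_l)^2\,\frac{\cD_{jl}(W\Phi)}W\le\sum_{j<l}(z_j-z_l)^2\,\Phi_{jj}\Phi_{ll}
\end{equation}
at every point of $\cH$, for every orthonormal basis and every $z\in\R^d$.
\end{definition}

By Equation~(\ref{eq:lagrange}), the right side of Equation~(\ref{eq:admissible}) equals
\begin{equation}\label{eq:rhs}
w\Tr(\Phi Z^2)-\bigl(\Tr\Phi Z\bigr)^2 .
\end{equation}

\begin{theorem}\label{thm:master}
If $(W,\Phi)$ is $w$-admissible, then
\[
\frac{\E\bigl[W(M)\Tr(M\Phi(M))\bigr]}{\E\,W(M)}\le w\sum_{i=1}^mR_{A_i}(w/d).
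\]
\end{theorem}
\begin{proof}
Fix $i$ and use the basis formed by the columns of $U_i$.
Take $c_{jl}$ and $\gamma_{jl}$ from Lemma~\ref{lem:weights} with $A=A_i$, and put $g_j=\Phi(M)_{jj}$.
We apply Lemma~\ref{lem:parts} to $W\Phi$, and then integrate Equation~(\ref{eq:admissible}) over the vectors $z(\zeta)$.
This gives
\[
\E\Bigl[W\sum_{j<l}c_{jl}(g_j-g_l)\Bigr]
=\E\sum_{j<l}\gamma_{jl}\,\cD_{jl}(W\Phi)
\le\E\Bigl[W\sum_{j<l}\gamma_{jl}\,g_jg_l\Bigr].
\]
Multiply Equation~(\ref{eq:identity}) by $W$ and take expectations.
The left side is at most $0$ and the integral is nonnegative, so
\[
\E\Bigl[W\sum_ja_jg_j\Bigr]\le wR_{A_i}(w/d)\,\E\,W .
\]
Since $\sum_ja_jg_j=\Tr(U_iA_iU_i^*\,\Phi(M))$, summing over $i$ finishes the proof.
\end{proof}

\section{Unitary rotations}\label{sec:unitary}

\subsection{The R-transform}

Our first admissible pair is the resolvent, evaluated at the point where its trace is $w$.

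\begin{proof}[Proof of Theorem~\ref{thm:R}, and of Theorem~\ref{thm:mean} for $\beta=2$]
Let $w=du$, $W=1$, and $\Phi(Y)=(xI-Y)^{-1}$ with $x=K_Y(u)$.
Then $\Tr\Phi=w$, and $\Phi$ is smooth by the implicit function theorem.
We have $\partial_X\Phi=\Phi X\Phi-(\partial_Xx)\Phi^2$, and this has trace $0$.
Solving for $\partial_Xx$ gives
\[
\Tr(X\,\partial_X\Phi)=\Tr(X\Phi X\Phi)-\frac{(\Tr X\Phi^2)^2}{\Tr\Phi^2}\le\Tr(X\Phi X\Phi).
\]
For $X=X_\epsilon$ the right side is $2\Phi_{jj}\Phi_{ll}+2\re(\epsilon^2\Phi_{lj}^2)$.
The second term cancels when we sum over $\epsilon\in\{1,\sqrt{-1}\}$.
Hence $\cD_{jl}\Phi\le\Phi_{jj}\Phi_{ll}$, and the pair is $w$-admissible.

Since $\Tr(Y\Phi(Y))=xw-d=wR_Y(u)$, Theorem~\ref{thm:R} follows from Theorem~\ref{thm:master}.
As $\lambda_1(M)<K_M(u)$, we also get $\E\,\lambda_1(M)\le K(u)$ for every $u>0$.
\end{proof}

\subsection{Ratios of spherical integrals}

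The next lemma holds for both values of $\beta$ and every rank $k$.

\begin{lemma}\label{lem:ratio}
Let $\Psi:\cH\to(0,\infty)$ be smooth, convex and invariant.
Then for $0<w_1\le w_2$,
\[
\E\,\frac{F_{w_2}(M)}{\Psi(M)}\le\exp\Bigl(\frac{\beta k}2\int_{w_1}^{w_2}\sum_iR_{A_i}(w/d)\dd w\Bigr)\;\E\,\frac{F_{w_1}(M)}{\Psi(M)} .
\]
\end{lemma}
\begin{proof}
Fix $w$.
We show that the pair
\[
W=\frac{F_w}\Psi,\qquad\Phi=\frac wk\langle\Pi\rangle=\frac2{\beta k}\,\frac{\nabla F_w}{F_w}
\]
is $w$-admissible.
Clearly $\Tr\Phi=w$.
Differentiating the average gives $\Tr(X\,\partial_X\Phi)=\frac{\beta w^2}{2k}\Var(\Tr X\Pi)$, where the variance is taken under $\langle\cdot\rangle$.
Therefore
\[
\cD_{jl}\Phi=\frac{w^2}k\Bigl(\bigl\langle|\Pi_{jl}|^2\bigr\rangle-\bigl|\langle\Pi_{jl}\rangle\bigr|^2\Bigr).
\]
We have $\nabla\log W=\frac{\beta w}2\langle\Pi\rangle-\nabla\Psi/\Psi$.
In Equation~(\ref{eq:product}), the first of these two terms cancels $\frac{w^2}{k}|\langle\Pi_{jl}\rangle|^2$.
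So the left side of Equation~(\ref{eq:admissible}) is
\[
\frac{w^2}k\bigl\langle\cE(\Pi,\Pi)\bigr\rangle-\frac2{\beta\Psi}\,\cE(\Phi,\nabla\Psi).
\]
The term $\cE(\Phi,\nabla\Psi)$ is nonnegative by Lemma~\ref{lem:monotone}.
By Cauchy--Schwarz applied to the matrix $\Pi Z\Pi$, which has rank at most $k$,
\[
\cE(\Pi,\Pi)=\Tr(\Pi Z^2)-\Tr(\Pi Z\Pi Z)\le\Tr(\Pi Z^2)-\frac1k(\Tr\Pi Z)^2 .
\]
Averaging and using Jensen's inequality shows that $\frac{w^2}k\langle\cE(\Pi,\Pi)\rangle$ is at most the quantity in Equation~(\ref{eq:rhs}).
Thus the pair is admissible.

Now $\partial_w\log F_w(Y)=\frac{\beta k}{2w}\Tr(Y\Phi(Y))$, so Theorem~\ref{thm:master} gives
\[
\frac{\partial}{\partial w}\log\E\,\frac{F_w(M)}{\Psi(M)}\le\frac{\beta k}2\sum_iR_{A_i}(w/d).
\]
Integrating in $w$ proves the lemma.
\end{proof}

\subsection{The tail}

\begin{theorem}\label{thm:mgf}
Let $\beta=2$ and $1\le k\le d$.
For all $0<u_1\le u_2$,
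\[
\E\exp\bigl(d(u_2-u_1)S_k(M)\bigr)\le\exp\Bigl(kd\int_{u_1}^{u_2}\Bigl(K(u)-\frac k{du}\Bigr)\dd u\Bigr).
\]
\end{theorem}
\begin{proof}
Let $w_1=du_1$ and $w_2=du_2$.
By Lemma~\ref{lem:scaling},
\[
e^{(w_2-w_1)S_k(M)}\le\Bigl(\frac{u_2}{u_1}\Bigr)^{k(d-k)}\frac{F_{w_2}(M)}{F_{w_1}(M)} .
\]
Take expectations and apply Lemma~\ref{lem:ratio} with $\Psi=F_{w_1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail} for $\beta=2$]
If $\lambda_k(M)\ge x$, then $S_k(M)\ge kx$.
By Markov's inequality and Theorem~\ref{thm:mgf}, this has probability at most
\[
\exp\Bigl(-kd\int_{u_1}^{u_2}(x-K(u))\dd u\Bigr).
\]
By Lemma~\ref{lem:convex}, the supremum of the integral over $u_1\le u_2$ is $\cI(x)$.
\end{proof}

\section{Orthogonal rotations}\label{sec:orthogonal}

In this section $\beta=1$.
Two steps of Section~\ref{sec:unitary} fail here: the resolvent is not admissible, and the proof of Lemma~\ref{lem:scaling} does not apply to real projections.
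The first failure cannot be repaired.

\begin{remark}\label{rem:real}
Let $A$ and $B_0$ be nonzero and traceless, and let $B=UB_0U^T$ with $U$ Haar orthogonal.
By invariance, there is a $c>0$ with
\[
\E\,B_{ij}B_{kl}=c\bigl(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac2d\delta_{ij}\delta_{kl}\bigr).
\]
A traceless $Y$ has $R_Y(u)=u\tr Y^2+u^2\tr Y^3+u^3(\tr Y^4-2(\tr Y^2)^2)+O(u^4)$.
Hence
\[
\E R_{A+B}(u)-R_A(u)-R_{B_0}(u)
=\E\bigl[2\tr(ABAB)-8(\tr AB)^2\bigr]u^3+O(u^4).
\]
The coefficient of $u^3$ is $2c(d-10)\Tr(A^2)/d^2$.
So Theorem~\ref{thm:R} fails for $\beta=1$ when $d\ge11$.
\end{remark}

\subsection{The mean}

We get around both failures by testing the real matrix against \emph{complex} vectors.
For a real symmetric $Y$ and $w>0$, in this subsection $\langle\cdot\rangle$ denotes the average over unit vectors $v\in\C^d$ with weight $e^{wv^*Yv}$.
Let $\lambda_1,\dots,\lambda_d$ be the eigenvalues of $Y$.
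In a real eigenbasis, the coordinates of $v$ have independent uniform phases, independent of their squared moduli $D_1,\dots,D_d$.
The vector $D$ has density proportional to $\exp(w\sum_r\lambda_rD_r)$ on the simplex.

\begin{lemma}\label{lem:simplex}
For $r\ne s$ we have $\langle D_r^2+D_s^2-4D_rD_s\rangle\le2\langle D_r-D_s\rangle^2$.
\end{lemma}
\begin{proof}
For a nonempty multiset $\Lambda$ of reals, let $[\Lambda]$ be the convolution on $(0,\infty)$ of the functions $w\mapsto e^{\lambda w}$ for $\lambda\in\Lambda$.
It is positive and log-concave in $w$ \cite{Prekopa}, and
\begin{equation}\label{eq:rules}
(\partial_w-a)[\Lambda,a]=[\Lambda],\qquad[\Lambda,a]-[\Lambda,b]=(a-b)[\Lambda,a,b].
\end{equation}
Put $f=[\Lambda,a,b]$.
The first rule gives
\[
[\Lambda,a][\Lambda,b]-[\Lambda][\Lambda,a,b]=(f')^2-ff''\ge0 .
\]
In other words, the ratio $[\Lambda,a]/[\Lambda]$ can only decrease when $\Lambda$ is enlarged.
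Using this twice,
\begin{equation}\label{eq:submodular}
\frac{[\Lambda,a,b,a,b]}{[\Lambda,a,b]}
=\frac{[\Lambda,a,b,a]}{[\Lambda,a,b]}\cdot\frac{[\Lambda,a,b,a,b]}{[\Lambda,a,b,a]}
\le\frac{[\Lambda,a]}{[\Lambda]}\cdot\frac{[\Lambda,a,b]}{[\Lambda,a]}
=\frac{[\Lambda,a,b]}{[\Lambda]} .
\end{equation}

Now let $\Lambda$ be the spectrum of $Y$, and let $a=\lambda_r$ and $b=\lambda_s$.
Then $[\Lambda]$ is the integral of $\exp(\sum_q\lambda_qt_q)$ over $t\ge0$ with $\sum_qt_q=w$.
Inserting a factor $t_r$, $t_rt_s$ or $t_r^2/2$ produces $[\Lambda,a]$, $[\Lambda,a,b]$ or $[\Lambda,a,a]$ respectively.
With $t=wD$, the second rule in Equation~(\ref{eq:rules}) gives
\[
w\langle D_r-D_s\rangle=(a-b)\frac{[\Lambda,a,b]}{[\Lambda]},
\qquad
w^2\langle D_r^2+D_s^2-4D_rD_s\rangle=2(a-b)^2\frac{[\Lambda,a,a,b,b]}{[\Lambda]} .
\]
The lemma now follows from Equation~(\ref{eq:submodular}).
\end{proof}

\begin{lemma}\label{lem:realadm}
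For $\beta=1$, the pair $W=1$, $\Phi=w\langle vv^*\rangle$ is $w$-admissible.
\end{lemma}
\begin{proof}
The matrix $\Phi$ is real symmetric, with trace $w$ and eigenvalues $w\langle D_r\rangle$.
In any real orthonormal basis,
\[
\frac{\cD_{jl}\Phi}{w^2}=\frac12\Var\bigl(2\re v_j\overline{v_l}\bigr)
=\bigl\langle|v_j|^2|v_l|^2\bigr\rangle+\re\bigl\langle v_j^2\,\overline{v_l}^{\,2}\bigr\rangle-2\bigl\langle v_j\overline{v_l}\bigr\rangle^2 .
\]
We multiply by $(z_j-z_l)^2$, sum over $j<l$, and consider the three terms in turn.

By Equation~(\ref{eq:lagrange}), the first contributes $\langle v^*Z^2v-(v^*Zv)^2\rangle$.
By Jensen's inequality, $w^2$ times this is at most the quantity in Equation~(\ref{eq:rhs}).
It remains to show that the other two contributions have a nonpositive sum.

By Equation~(\ref{eq:lagrange}) again, the second contributes
\[
\Bigl\langle\re\bigl[(v^TZ^2v)\,\overline{v^Tv}\bigr]-|v^TZv|^2\Bigr\rangle .
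\]
We pass to a real eigenbasis of $Y$ and average over the phases.
The expression becomes
\[
\Bigl\langle\sum_r\bigl((Z^2)_{rr}-Z_{rr}^2\bigr)D_r^2-4\sum_{r<s}Z_{rs}^2D_rD_s\Bigr\rangle
=\sum_{r<s}Z_{rs}^2\,\langle D_r^2+D_s^2-4D_rD_s\rangle .
\]
By Equation~(\ref{eq:Eform}), the third contributes $-2\sum_{r<s}Z_{rs}^2\langle D_r-D_s\rangle^2$.
The sum of the two is nonpositive by Lemma~\ref{lem:simplex}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean} for $\beta=1$]
Regard $M$ as a Hermitian matrix and take the logarithmic derivative in Lemma~\ref{lem:scaling} with $k=1$.
This gives
\[
\lambda_1(M)\le\langle v^*Mv\rangle+\frac{d-1}w .
\]
By Lemma~\ref{lem:realadm} and Theorem~\ref{thm:master}, $\E\langle v^*Mv\rangle\le\sum_iR_{A_i}(w/d)$.
Taking $w=du$, we get $\E\,\lambda_1(M)\le K(u)-\frac1{du}$ for every $u>0$.
\end{proof}

\subsection{The tail}

We now return to the real spherical integral $F_w$, with $k=1$.
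Fix $x$ and put
\[
\psi_w(Y)=w^{d/2-1}e^{-wx/2}F_w(Y).
\]
This need not increase with $w$ when $\lambda_1(Y)\ge x$, but an averaged statement is true.

\begin{lemma}\label{lem:abel}
Suppose that $\lambda_1(Y)\ge x$ and $0<h\le w_2-w_1$, where $w_1>0$.
Then
\[
\int_{w_1}^{w_1+h}\psi_w(Y)\dd w\le2\sqrt{h(w_2-w_1)}\;\psi_{w_2}(Y).
\]
\end{lemma}
\begin{proof}
The squared coordinates of a uniform real unit vector are Dirichlet with all parameters $\frac12$.
So $\psi_w(Y)$ is a constant multiple of the convolution of the $d$ functions $w^{-1/2}e^{(\lambda_r(Y)-x)w/2}$.
Separating the factor $r=1$, we can write
\[
\psi_w(Y)=\int_0^w(w-\tau)^{-1/2}e^{\kappa(w-\tau)}g(\tau)\dd\tau
\]
with $\kappa\ge0$ and $g\ge0$.
Since $e^{\kappa(w-\tau)}\le e^{\kappa(w_2-\tau)}$ for $w\le w_2$, it suffices to show that
\[
\sqrt{w_2-\tau}\int_{\max(w_1,\tau)}^{w_1+h}\frac{\mathrm dw}{\sqrt{w-\tau}}\le2\sqrt{h(w_2-w_1)}
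\qquad\text{for }\tau<w_1+h .
\]
For $\tau\ge w_1$ this holds because the integral is at most $2\sqrt h$.
For $b=w_1-\tau>0$ the integral is at most $2h/\sqrt{b+h}$, and $(w_2-w_1+b)/(h+b)\le(w_2-w_1)/h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail} for $\beta=1$]
We may assume $\cI(x)>0$.
Let $f(w)=x-K(w/d)$.
Choose $0<w_1<w_2$ with $f\ge0$ on $[w_1,w_2]$, and put $J=\int_{w_1}^{w_2}f$.
Define $\eta$, $w'$ and $h$ by
\[
\eta=\frac1{2(1+J)},\qquad\frac1{w'}=\frac{1-\eta}{w_1}+\frac\eta{w_2},\qquad h=w'-w_1=\frac{\eta\,w'(w_2-w_1)}{w_2}.
\]

We first claim that $\int_{w_1}^{w'}f\le1$.
In the variable $\sigma=1/w$, the function $f$ is nonnegative and concave by Lemma~\ref{lem:convex}, and $[w_1,w']$ is the rightmost fraction $\eta$ of the whole interval.
The mean of a nonnegative concave function is at least half of its maximum, so this part carries at most a fraction $2\eta$ of $\int f\dd\sigma$.
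The Jacobian $\sigma^{-2}$ is decreasing, so it can only reduce this fraction.
Hence $\int_{w_1}^{w'}f\le2\eta J\le1$.

Now let $\Psi=\int_{w_1}^{w'}\psi_w\dd w$, which is smooth, positive, convex and invariant.
For $w\in[w_1,w']$, Lemma~\ref{lem:ratio} gives
\[
\E\,\frac{\psi_{w_2}(M)}{\Psi(M)}
\le\frac w{w_2}\exp\Bigl(-\frac12\int_w^{w_2}f\Bigr)\,\E\,\frac{\psi_w(M)}{\Psi(M)}
\le\frac{w'}{w_2}\,e^{(1-J)/2}\;\E\,\frac{\psi_w(M)}{\Psi(M)} .
\]
Integrating over $w\in[w_1,w']$, we obtain
\[
h\,\E\,\frac{\psi_{w_2}(M)}{\Psi(M)}\le\frac{w'}{w_2}\,e^{(1-J)/2}.
\]
Lemma~\ref{lem:abel} and Markov's inequality now give
\[
\Prob\{\lambda_1(M)\ge x\}\le\frac{2w'}{w_2}\sqrt{\frac{w_2-w_1}h}\;e^{(1-J)/2}
=2\sqrt{\frac{w'}{\eta w_2}}\;e^{(1-J)/2}\le2\sqrt{2e}\,\sqrt{1+J}\;e^{-J/2}.
\]
We have $2\sqrt{2e}<5$, and by Lemma~\ref{lem:convex} we may let $J$ increase to $d\,\cI(x)$.
\end{proof}

\section{Applications}\label{sec:applications}

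\subsection{Sharpness of the edge}

The following description of $\rho$ is well known.
We include a proof because it also shows that Theorem~\ref{thm:mean} is optimal.

\begin{corollary}\label{cor:edge}
Let $\mu=\mu_{A_1}\boxplus\dots\boxplus\mu_{A_m}$.
Then $\rho=\max\operatorname{supp}\mu$.
Moreover, no smaller function of $\mu_{A_1},\dots,\mu_{A_m}$ bounds $\E\,\lambda_1(M)$ in all dimensions.
\end{corollary}
\begin{proof}
Let $\rho'=\max\operatorname{supp}\mu$ and let $G_\mu$ be the Cauchy transform of $\mu$.
Additivity of the R-transform gives $K(G_\mu(x))=x$ for large $x$.
Both sides are real analytic on $(\rho',\infty)$, so they agree there, and hence $\rho\le\rho'$.

Conversely, replace each $A_i$ by $A_i\otimes I_N$.
This does not change $K$.
As $N\to\infty$, the spectral distribution of $M$ converges to $\mu$ \cite{Voiculescu}, so $\liminf\E\,\lambda_1(M)\ge\rho'$.
By Theorem~\ref{thm:mean}, $\rho'\le\rho$ and $\E\,\lambda_1(M)\to\rho$.
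\end{proof}

\subsection{A Bernstein inequality}

\begin{corollary}\label{cor:bernstein}
Suppose that $\tr A_i=0$ and $\lambda_1(A_i)\le b$ for all $i$, and that $\sigma^2=\sum_i\tr A_i^2>0$.
Then $\E\,\lambda_1(M)\le2\sigma+b$.
For $t\ge0$, put
\[
J=\frac43\cdot\frac{d\,\sqrt\sigma\;t^{3/2}}{(\sigma+b)^2+bt}.
\]
Then $\Prob\{\lambda_1(M)\ge2\sigma+b+t\}$ is at most $e^{-J}$ if $\beta=2$, and at most $5\sqrt{1+J}\,e^{-J/2}$ if $\beta=1$.
\end{corollary}
\begin{proof}
Let $0<u<1/b$ and $\omega=K_{A_i}(u)$.
Jensen's inequality gives $\omega\ge1/u>b$.
Since $\tr A_i=0$,
\[
\frac{uR_{A_i}(u)}\omega=u-\frac1\omega=\frac1{\omega^2}\tr\bigl[A_i^2(\omega I-A_i)^{-1}\bigr]\le\frac{\tr A_i^2}{\omega^2(\omega-b)} .
\]
Hence $R_{A_i}(u)\le u\tr A_i^2/(1-bu)$, and so
\[
K(u)\le\frac1u+\frac{\sigma^2u}{1-bu}.
\]
The minimum of the right side is $2\sigma+b$, which gives the bound on the mean.

Solving a quadratic shows that the right side is at most $2\sigma+b+s$ on an interval of length $\sqrt{s(4\sigma+s)}/((\sigma+b)^2+bs)$.
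Therefore
\[
d\,\cI(2\sigma+b+t)\ge d\int_0^t\frac{\sqrt{s(4\sigma+s)}}{(\sigma+b)^2+bs}\dd s\ge J .
\]
Both bounds in Theorem~\ref{thm:tail} are decreasing in $d\,\cI(x)$.
\end{proof}

Take $\sigma=1$ and $t=sd^{-2/3}$, and let $b\to0$.
The exponents become $\frac43s^{3/2}$ and $\frac23s^{3/2}$, which are those of the upper tails of the two Tracy--Widom laws.
So the constants $2$ and $\frac43$ cannot be improved.

\subsection{The free bound holds with constant probability}

\begin{corollary}\label{cor:constant}
If $\beta=2$, then $\Prob\{\lambda_1(M)\le\rho\}\ge1/e$.
\end{corollary}
\begin{proof}
The case $m=1$ is trivial, so let $m\ge2$.
We use the following theorem of Knutson and Tao \cite{KT}.
If $A$ and $B$ have simple spectra $a$ and $b$, then on the hyperplane determined by the trace, the ordered spectrum $c$ of $A+UBU^*$ has density
\[
C_d\,\frac{V(c)}{V(a)V(b)}\,\mathrm{vol}\,\mathcal P(a,b,c).
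\]
Here $V$ is the Vandermonde product, and $\mathcal P(a,b,c)$ is the polytope of honeycombs with boundary $(a,b,c)$.
Its defining inequalities are jointly linear in $a,b,c$ and the interior coordinates.

Suppose first that all the $A_i$ have simple spectra, and apply this to the successive partial sums of $M$.
The intermediate Vandermonde factors cancel.
So the spectrum $c$ of $M$ is a linear image of a random point of a convex polytope, with density proportional to the log-concave function $V(c)$.
By Pr\'ekopa's theorem \cite{Prekopa}, the law of $\lambda_1(M)$ is log-concave.
This property passes to weak limits, so it holds for all $A_i$.

A log-concave real random variable is at most its mean with probability at least $1/e$ \cite{LV}.
The corollary now follows from Theorem~\ref{thm:mean}.
\end{proof}

\begin{example}
Let $d$ be even and $m\ge2$, and let each $A_i$ have eigenvalues $\pm1$ with equal multiplicity.
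Then $M$ is a sum of $m$ random reflections, the continuous analogue of a union of $m$ random perfect matchings.
Here $R_{A_i}(u)=(\sqrt{1+4u^2}-1)/(2u)$, and $\rho=2\sqrt{m-1}$ is the Ramanujan bound.
So
\[
\E\,\lambda_1(M)\le2\sqrt{m-1}
\]
in every even dimension, over $\R$ or $\C$.
Over $\C$, the bound $\lambda_1(M)\le2\sqrt{m-1}$ holds with probability at least $1/e$.
\end{example}

\section{Conclusions}\label{sec:conclusions}

Finite free probability showed that free convolution gives exact bounds in a fixed dimension once the characteristic polynomial has been averaged.
For the largest eigenvalue of a sum of rotated matrices, we have seen that this averaging is not needed.
The same function $K$ bounds the mean and, through its integral, the whole upper tail.

\subsection{Further Research}

We have treated only the additive convolution and only the outer edges of the spectrum.
We do not know whether the multiplicative and rectangular inequalities of \cite{MSS} have similar counterparts, or whether the method can keep eigenvalues out of interior gaps.
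Each would need a replacement for Lemma~\ref{lem:weights}.
We also do not know whether the prefactor in the real case of Theorem~\ref{thm:tail} can be removed.
Finally, Lemma~\ref{lem:parts} is the only place where the randomness enters Theorem~\ref{thm:master}.
It would be interesting to know what survives when the rotations are replaced by permutations.

\end{document}
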